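\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\reg}{^{\mathrm{reg}}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[Gaussian moments of degenerate Eisenstein series]{Gaussian moments of degenerate Eisenstein series and Epstein zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate every finite even moment of the regularized degenerate Eisenstein series on $GL(n)$, $n\ge 3$, as the spectral parameter grows. These are the even moments of order less than $n$, and they agree with the Random Wave Conjecture. We deduce the conjecture on compact sets for moments of order less than $n/2$, and show that it fails beyond order $2n+6+8/(n-2)$. For almost every lattice, we obtain asymptotic formulas for the even moments of order less than $n/2$ of the Epstein zeta function on the critical line, and a pointwise bound whose exponent tends to zero with $1/n$.
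\end{abstract}

\maketitle

\section{Introduction}

A basic question about automorphic forms of large eigenvalue is how their values are distributed. The Random Wave Conjecture of Berry \cite{Be}, extended to Eisenstein series by Hejhal and Rackner \cite{HR}, predicts Gaussian behaviour. In its usual arithmetic form \cite[Conjecture 1.1]{Hu}, it asks that the normalized moments tend to those of a Gaussian. For the Eisenstein series on the modular surface, the second moment is due to Luo and Sarnak \cite{LS}. Djankovi\'c and Khan \cite{DK1,DK2} formulated and proved a version for the fourth moment, using Zagier's regularization \cite{Za} to integrate over the whole surface. The fourth moment of Hecke--Maass cusp forms is the subject of a recent preprint of Zhu \cite{Zhu}. As far as we know, no even moment beyond the fourth has been evaluated for individual automorphic forms of growing eigenvalue, on any group.

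Let $n\ge3$, and let $X_n$ be the space of lattices of covolume one in $\R^n$, with its invariant probability measure $\mu$. The Epstein zeta function and the degenerate Eisenstein series are the meromorphic continuations of
\[
Z(L,s)=\sum_{v\in L\setminus\{0\}}|v|^{-s},\qquad E(L,s)=\frac{Z(L,s)}{2\zeta(s)}.
\]
In this normalization the critical line is $s=\frac n2+it$. Zhang \cite{Zh} proved quantum unique ergodicity for $E(L,\frac n2+it)$, which is a statement about the second moment; see also \cite{CDK}. The functional equation relates $L$ to its dual lattice, so the appropriate model is a complex Gaussian. With $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, the prediction is that
\begin{equation}\label{RWC}
\lim_{t\to\infty}\Big(\frac{\xi(n)}{\log t}\Big)^{\frac{a+b}{2}}\int_\Omega E(L,\tfrac n2+it)^a\,\overline{E(L,\tfrac n2+it)}^{\,b}\,d\mu(L)=\delta_{a,b}\,a!\,\mu(\Omega)
\end{equation}
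for integers $a,b\ge0$ and compact sets $\Omega\subset X_n$.

How might one reach the higher moments? The natural tool on $X_n$ is Rogers' formula \cite{Ro}, which is known to give Gaussian limits as $n\to\infty$ (see for example \cite{SS1}). For fixed $n$ there are two obstacles. The first is that $E$ is not even square integrable. The second is that the variance of $E$ is spread evenly over lattice vectors of all lengths between $1$ and $t$. Vectors of very different lengths satisfy many linear relations, and the trivial bound for their contribution exceeds the main term by a power of $t$.

We remove the first obstacle by subtracting two incomplete Eisenstein series, which account for the short vectors of $L$ and of its dual. The result is an automorphic function $E\reg$, defined in the next section. It differs from $E$ by a bounded amount on compact sets, and it belongs to $L^{2k}(X_n)$ precisely when $2k<n$. Our main result evaluates all of these moments. Throughout the paper,
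\[
p\ \text{ denotes the largest even integer less than } n.
\]

\begin{thm}[Gaussian moments of the regularized Eisenstein series]\label{Global}
Let $n\ge3$, and let $a,b\ge 0$ be integers with $1\le a+b\le p$. As $t\to\infty$, we have
\begin{multline*}
\int_{X_n}E\reg(L,\tfrac n2+it)^a\,\overline{E\reg(L,\tfrac n2+it)}^{\,b}\,d\mu(L)\\
=\delta_{a,b}\,a!\Big(\frac{\log t}{\xi(n)}\Big)^a+O\big((\log t)^{\frac{a+b-1}{2}}(\log\log t)^4\big).
\end{multline*}
\end{thm}

\noindent Thus the sixth moment is Gaussian for $n\ge7$, the eighth for $n\ge9$, and so on. The proof also gives joint moments of translates. This allows us to localize, at the cost of halving the range.

\begin{thm}[Random Wave Conjecture on compact sets]\label{Local}
Formula \eqref{RWC} holds for every compact $\Omega\subset X_n$, provided that $a+b<n/2$.
\end{thm}

\noindent We may also fix the lattice and let $t$ vary, which is the classical moment problem for $Z(L,s)$. Let $d_k$ denote the $k$-fold divisor function.

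\begin{thm}[Moments of generic Epstein zeta functions]\label{Epstein}
Let $n\ge3$. For almost every $L\in X_n$ and every positive integer $k<n/4$, we have
\[
\int_0^T|Z(L,\tfrac n2+it)|^{2k}\,dt\sim k!\,\Big(\frac{4}{\xi(n)}\Big)^k\Big(\sum_{j\ge1}\frac{d_k(j)^2}{j^{n}}\Big)\,T\log^kT
\]
as $T\to\infty$. Moreover, for almost every $L$ and all $t\ge2$,
\begin{equation}\label{pointwise}
Z(L,\tfrac n2+it)\ll_L t^{1/p}\log^3t.
\end{equation}
\end{thm}

\noindent Gaussian moments were conjectured by Heap and Sahay \cite{HS} for another zeta function without an Euler product, the Hurwitz zeta function with a typical irrational shift. Pointwise bounds for almost all lattices were considered in \cite{AS}. The second moment leads to the exponent $\frac12$ in every dimension, whereas the exponent in \eqref{pointwise} is at most $\frac1{n-2}$. For comparison, Blomer \cite{Bl} showed that for $n\ge4$ the best exponent valid for all lattices is $\frac{n-2}4$. The large values at rational lattices which are responsible for this also force some restriction on $a+b$ in \eqref{RWC}.

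\begin{thm}[Failure for high moments]\label{Fail}
Let $n\ge3$, let $q>2n+6+\frac8{n-2}$, and let $\Omega\subset X_n$ be compact with non-empty interior. There is $c>0$ such that $\int_\Omega|E(L,\frac n2+it)|^q\,d\mu(L)>t^c$ for arbitrarily large $t$.
\end{thm}

\noindent The number of Gaussian moments on compact sets therefore has exact order of magnitude $n$. We do not determine the precise threshold, and we do not prove convergence in distribution for fixed $n$.

Theorems \ref{Global}--\ref{Epstein} rest on a Wick formula, Proposition \ref{Wick}. Its starting point is that $|x|^{-n/2-it}$ has a Fourier transform of the same shape, so that in Rogers' formula for the $k$th moment the terms of rank $r$ and $k-r$ behave alike. We separate tuples of vectors according to whether their directions lie near a subspace of small dimension, much as in the broad--narrow method of Bourgain and Guth \cite{BG}. What survives is a sum of inner products of Hecke translates on $GL(k/2)$, to which only monomial matrices contribute.

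\section{Degenerate Eisenstein series}

We write vectors as rows, and denote the dual of $L$ by $L^*$. The map $L\mapsto L^*$ preserves $\mu$. The series $Z(L,s)$ converges for ${\rm Re}(s)>n$. Its continuation has a single pole, at $s=n$, grows polynomially in vertical strips, and satisfies
\[
Z(L,s)=c(s)Z(L^*,n-s),\qquad c(s)=\pi^{s-n/2}\,\frac{\Gamma(\frac{n-s}2)}{\Gamma(\frac s2)}.
\]
Put $e(y)=e^{2\pi iy}$ and $\hat F(z)=\int F(x)e(-x\cdot z)\,dx$. For $0<{\rm Re}(s)<n$, the Fourier transform of $|x|^{-s}$ is $c(s)|z|^{s-n}$. On the critical line we have $|c(s)|=1$, and $|\zeta(s)|\asymp1$ because $n\ge3$.

For $s=\frac n2+it$ we define
\[
Z\reg(L,s)=Z(L,s)-\sum_{\substack{v\in L\\0<|v|<1}}|v|^{-s}-c(s)\sum_{\substack{v\in L^*\\0<|v|<1}}|v|^{s-n},\qquad E\reg(L,s)=\frac{Z\reg(L,s)}{2\zeta(s)}.
\]
The two subtracted sums are bounded, uniformly in $t$, when $L$ stays in a compact set.

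\smallskip

{\em Remark:} For each $t$, the integral of $|E\reg|^n$ diverges, so that Theorem \ref{Global} covers all finite even moments. To see this, let the shortest vector $v$ of $L$ have length $\lambda\to0$, and keep the shape of $L/\Z v$ in a compact set. The Bessel expansion \cite{Te} gives $Z(L,s)=2\zeta(s)\lambda^{-s}+o(\lambda^{-1})$. The first subtracted sum runs over multiples of $v$. The second is a Riemann sum over $L^*\cap v^\perp$, which has covolume $\lambda$. Hence
\[
Z\reg(L,s)=\frac{2-c(s)\,{\rm vol}(S^{n-2})+o(1)}{(s-1)\lambda},
\]
and ${\rm vol}(S^{n-2})\ne2$. The set of such lattices with $y\le\lambda\le2y$ has measure $\asymp y^n$, and the claim follows.

\smallskip

We now fix notation for Sections 3--6. Let $T$ be a large power of $2$, and put
\[
\ell=\log T,\qquad K=e^{(\log\ell)^2},\qquad K_1=e^{(\log\ell)^3},\qquad K_2=e^{(\log\ell)^4}.
\]
Each term of the sequence $\ell,K,K_1,K_2,T$ eventually exceeds any fixed power of the one before. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. A smooth function is \emph{tame} if it and each of its derivatives are bounded by fixed powers of $K$, the power being allowed to depend on the derivative. All implied constants may depend on $n$.

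The letter $R$ runs over $2^{\Z}$. Fix a smooth $\phi\ge0$, supported in $[\frac12,2]$, such that $\sum_R\phi(r/R)=1$ for $r>0$. For $T\le|t|\le2T$ put
\[
F_{t,R}(x)=|x|^{-n/2-it}\phi(|x|/R),\qquad F_t(x)=\sum_{K_2\le R\le T/K_2}F_{t,R}(x)=|x|^{-n/2-it}\,W(|x|).
\]
The function $W$ defined by the last equality has bounded total variation. It equals $1$ on $[2K_2,T/(2K_2)]$ and vanishes outside $[K_2/2,2T/K_2]$.

\section{Siegel transforms and Rogers' formula}

The Siegel transform of a function $F$ on $\R^n$ is $\Theta F(L)=\sum_{v\in L\setminus\{0\}}F(v)$. We identify a $k$-tuple of vectors with the $k\times n$ matrix $\bx$ having rows $x_1,\dots,x_k$. For a rational subspace $V\subset\R^k$, let $H(V)$ be the covolume of $V\cap\Z^k$. Let $V^n$ be the space of matrices with all columns in $V$, with its Euclidean measure. For $k<n$, Rogers' formula \cite{Ro} (see \cite[Theorem 1.5]{SS2}) states that
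\begin{equation}\label{Rogers}
\int_{X_n}\sum_{\bx\in L^k}\Phi(\bx)\,d\mu(L)=\sum_VH(V)^{-n}\int_{V^n}\Phi
\end{equation}
for measurable $\Phi\ge0$. The sum is over all rational subspaces, and $V=0$ contributes $\Phi(0)$. By \cite{Sc} there are $O(H^k)$ subspaces with $H(V)\le H$, so that
\begin{equation}\label{Schmidt}
\sum_VH(V)^{-n}<\infty.
\end{equation}

Put $h(x)=(1+|x|)^{-n-1}$. If $\dim V=r$, then some projection of $V$ onto $r$ coordinates has Jacobian at least $\binom kr^{-1/2}$. Therefore
\begin{equation}\label{hint}
\int_{V^n}\prod_{i=1}^kh(x_ig)\,d\bx\ll|\det g|^{-r},
\end{equation}
uniformly in $V$ and $g\in GL_n(\R)$. It follows that $\Theta h\in L^p(X_n)$, and that \eqref{Rogers} holds with absolute convergence for Schwartz functions $\Phi$. For these, Fourier inversion also gives
\begin{equation}\label{dual}
\int_{V^n}\Phi=\int_{(V^\perp)^n}\hat\Phi.
\end{equation}

We apply these formulas to functions of the form
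\begin{equation}\label{shape}
F(x)=|x|^{-n/2-it}\,b(x/R),\qquad T\le|t|\le2T,
\end{equation}
where $b$ is smooth and supported in $\frac14\le|y|\le4$. With $\eta=2\pi Rz/t$ we have
\begin{equation}\label{FT}
\hat F(z)=R^{n/2-it}\int_{\R^n}|y|^{-n/2}\,b(y)\,e^{-it(\log|y|+\eta\cdot y)}\,dy.
\end{equation}
The only stationary point is $y=-\eta/|\eta|^2$, and it is non-degenerate. By \cite[Theorems 7.7.1 and 7.7.5]{Ho},
\begin{equation}\label{SP}
\hat F(z)\ll\begin{cases}(R/T)^{n/2}\big(|b(-\eta/|\eta|^2)|+T^{-1}\|b\|_{C^\nu}\big),&\frac18\le|\eta|\le8,\\[2pt]
R^{n/2}\big(T(1+|\eta|)\big)^{-A}\|b\|_{C^A},&\text{otherwise},\end{cases}
\end{equation}
for every positive integer $A$. Here and below, $\nu$ is a sufficiently large integer depending only on $n$.

\begin{lem}\label{OneScale}
Let $Q$ be a positive definite $n\times n$ matrix whose eigenvalues are $\gg K^{-2}$ and $\ll1$. Let $F$ be as in \eqref{shape}, and suppose that $|yQ^{-1/2}|\ll1$ on the support of $b$ and that $\min(R,T/R)^n(\det Q)^{1/2}\gg1$. Then
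\[
\|\Theta F\|_p\ll(\det Q)^{1/4}\big(\|b\|_\infty+T^{-1/2}\|b\|_{C^\nu}\big).
\]
\end{lem}

\begin{proof}
Scale $b$ so that the last factor is $1$. Put $v=R^n(\det Q)^{1/2}$ and $v_*=(T/R)^n(\det Q)^{1/2}$. By the support condition, \eqref{SP}, and the inequality $K^{n+1}\le T^{1/2}$, we have
\[
F(x)\ll\frac{(\det Q)^{1/4}}{v^{1/2}}\,h\Big(\frac{xQ^{-1/2}}{R}\Big),\qquad
\hat F(z)\ll\frac{(\det Q)^{1/4}}{v_*^{1/2}}\,h\Big(\frac{zQ^{-1/2}}{T/R}\Big).
\]
Apply \eqref{Rogers} to the tensor product $\Phi$ of $p/2$ copies of $F$ and $p/2$ copies of $\overline F$. If $\dim V=r$, then \eqref{hint}, applied to the two sides of \eqref{dual}, gives
\[
\int_{V^n}\Phi\ll(\det Q)^{p/4}\min\big(v^{r-p/2},\,v_*^{p/2-r}\big)\ll(\det Q)^{p/4}.
\]
Now sum over $V$ using \eqref{Schmidt}.
\end{proof}

\begin{lem}\label{Approx}
Uniformly for $T\le t\le2T$ and $L\in X_n$, we have
\[
Z\reg(L,\tfrac n2+it)=\sum_{1\le R\le T/64}\Theta F_{t,R}(L)+O\big(1+\Theta h(L)+\Theta h(L^*)\big).
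\]
\end{lem}

\begin{proof}
Put $Y=T/64$, and for complex $s$ let $f_R(x)=|x|^{-s}\phi(|x|/R)$. For ${\rm Re}(s)>n$ we have $Z=\sum_R\Theta f_R$. Poisson summation in the terms with $R>Y$ gives
\[
Z(L,s)=\sum_{R\le Y}\Theta f_R(L)+\hat f_1(0)\sum_{R>Y}R^{n-s}+\Theta G(L^*),\qquad G(z)=\sum_{R>Y}\hat f_R(z).
\]
The first sum is finite, the second is geometric, and the series for $\Theta G(L^*)$ converges locally uniformly for all $s$. So we may continue the identity to $s=\frac n2+it$. There the middle term is $O(Y^{n/2}|\hat f_1(0)|)$, which is negligible by \eqref{SP}.

Let $|z|\ge1$ and $R>Y$. The first case of \eqref{SP} occurs only if $R\asymp T$ and $|z|\ll1$, and summing the second case over $R$ shows that $G(z)\ll h(z)$. Now let $0<|z|<1$. Then $|\eta|<\frac18$ for all $R\le Y$, so $\sum_{R\le Y}\hat f_R(z)$ is negligible. Since $\sum_Rf_R=|x|^{-s}$ as tempered distributions, we get $G(z)=c(s)|z|^{s-n}+O(1)$. Finally, $\sum_{R<1}f_R(x)$ differs from $|x|^{-s}\mathbf 1_{|x|<1}$ by $O(h(x))$. Comparing with the definition of $Z\reg$ completes the proof.
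\end{proof}

Lemma \ref{OneScale} with $Q=I$ shows that each term of the sum in Lemma \ref{Approx} is bounded in $L^p$. Discarding $O(\log K_2)$ of them, we obtain
\begin{equation}\label{trim}
\big\|Z\reg(\cdot,\tfrac n2+it)-\Theta F_t\big\|_p\ll(\log\ell)^4,\qquad T\le t\le2T.
\end{equation}

\section{Proof of Theorem \ref{Global}}

With the later sections in mind, we consider a more general moment. Let $1\le k\le p$ and $T\le|t_i|\le2T$ for $1\le i\le k$. Let $\psi_1,\dots,\psi_k$ be even smooth functions on $S^{n-1}$ whose $C^j$-norms are bounded independently of $T$ for each $j$. We want to evaluate
\begin{equation}\label{goal}
\int_{X_n}\prod_{i=1}^k\Theta G_i\,d\mu,\qquad G_i(x)=\psi_i(x/|x|)\,F_{t_i}(x).
\end{equation}

Given $\bx$, let $U$ be the matrix with rows $u_i=x_i/|x_i|$. We write $\sigma_1(U)\ge\sigma_2(U)\ge\cdots$ for its singular values, with $\sigma_j(U)=0$ for $j>k$. For a smooth function $\omega$ on $(S^{n-1})^k$, put
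\[
\Phi_\omega(\bx)=\omega(U)\prod_{i=1}^kF_{t_i}(x_i),\qquad\M(\omega)=\int_{X_n}\sum_{\bx\in L^k}\Phi_\omega(\bx)\,d\mu(L).
\]
Then \eqref{goal} equals $\M(\psi)$, where $\psi(U)=\prod_i\psi_i(u_i)$. We begin with two situations in which the oscillation is decisive.

\begin{lem}\label{Negl}
Let $\omega$ be tame.
\begin{enumerate}
\item[(i)] If $\|\sum_it_iu_i\tp u_i\|\ge TK^{-2}$ on the support of $\omega$, then $\M(\omega)$ is negligible.
\item[(ii)] If $\sigma_j(U)\ge K^{-1}$ on the support of $\omega$, then the subspaces with $\dim V<j$ or $\dim V>k-j$ make a negligible total contribution to the expansion \eqref{Rogers} of $\M(\omega)$. In particular, $\M(\omega)$ is negligible if $j>k/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\beta$ be a tame probability density on the traceless symmetric matrices, supported in $\|S\|\le K^{-3}$. As $\mu$ is invariant, we may replace $\Phi_\omega(\bx)$ by $\int\Phi_\omega(\bx e^S)\beta(S)\,dS$. This integral has a tame amplitude and the phase $-\sum_it_i\log|u_ie^S|$. Up to sign and an error $O(TK^{-3})$, the gradient of the phase is the traceless part of $\sum_it_iu_i\tp u_i$. The latter matrix is singular because $k<n$, so its traceless part has at least half its norm. Repeated integration by parts shows that the integral is negligible. It vanishes unless $\|\bx\|\ll T$, so it is $\ll_AT^{-A}\prod_ih(x_i)$, and (i) follows.

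(ii) The function $\Phi_\omega$ vanishes on matrices of rank less than $j$, which disposes of the case $\dim V<j$. For $\dim V>k-j$ it suffices, by \eqref{Schmidt}, \eqref{hint} and \eqref{dual}, to show that $\hat\Phi_\omega(\bz)\ll_AT^{-A}\prod_ih(z_i)$ when $\bz$ has rank less than $j$.

Split each $F_{t_i}$ into its dyadic pieces. The Fourier transform of each resulting term is a $k$-fold integral of the form \eqref{FT}, with a tame amplitude. Suppose that $\big|y_i/|y_i|^2+\eta_i\big|\le T^{-1/4}$ for all $i$ at some point of the support. Then $U$ is within $O(T^{-1/4})$ of the matrix with rows $-|y_i|\eta_i$. This matrix has the same rank as $\bz$, contrary to the hypothesis on $\sigma_j(U)$. Hence the gradient of the phase is $\gg T^{3/4}(1+\max|\eta_i|)$ on the support, while its higher derivatives are $O(T)$. Integration by parts gives the required bound, since $1+|\eta_i|\gg(1+|z_i|)/T$.
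\end{proof}

Put $m=\lceil k/2\rceil$. Our next task is to remove the tuples whose directions lie close to a subspace of dimension less than $m$. Let $d^*Q=(\det Q)^{-(n+1)/2}dQ$ be the invariant measure on positive definite $n\times n$ matrices. Fix a smooth function $\chi\ge0$ on the symmetric matrices which is invariant under orthogonal conjugation, is supported in $\frac12I\le P\le2I$, and satisfies $\int\chi(Q^{-1})\,d^*Q=1$. Put
\[
\omega_Q(U)=\chi\big(Q^{-1/2}(U\tp U+K^{-2}I)Q^{-1/2}\big).
\]
The invariance of the measure gives $\int\omega_Q(U)\,d^*Q=1$ for all $U$.

Let $\rho_1^2\ge\dots\ge\rho_n^2$ be the eigenvalues of $Q$. On the support of $\omega_Q$ we have
\begin{equation}\label{rho}
\tfrac12\rho_i^2\le\sigma_i(U)^2+K^{-2}\le2\rho_i^2,\qquad1\le i\le n.
\end{equation}
So only those $Q$ with $\rho_1\asymp1$ and $\rho_n\asymp K^{-1}$ matter. They form a set of measure $K^{O(1)}$, on which $\omega_Q$ is uniformly tame. Thus
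\[
\omega^-=\int_{\rho_m<K^{-1/2}}\omega_Q\,d^*Q\qquad\text{and}\qquad\omega^+=1-\omega^-
\]
are tame and take values in $[0,1]$. By \eqref{rho}, we have $\sigma_m(U)\gg K^{-1/2}$ on the support of $\omega^+$, and $\omega^+(U)=1$ if $\sigma_m(U)\ge2K^{-1/2}$.

\begin{lem}\label{Narrow}
We have $\M(\psi\omega^-)\ll K^{-1/3}$.
\end{lem}

\begin{proof}
Put $y_i=u_iQ^{-1/2}$. Then $\omega_Q(U)=\chi(\sum_iy_i\tp y_i+K^{-2}Q^{-1})$. As a function of $(y_1,\dots,y_k)\in\R^{kn}$, the right hand side is supported in $|y_i|\le2$, and its derivatives are bounded uniformly in $Q$. Let $\kappa$ be a fixed bump function equal to $1$ for $|y|\le2$. Fourier inversion expresses $\omega_Q$ as an integral of the products $\prod_i\kappa(y_i)e(\lambda_i\cdot y_i)$ against a rapidly decreasing function of $(\lambda_1,\dots,\lambda_k)$.

Apply Lemma \ref{OneScale} to each of the $O(\ell)$ dyadic pieces of $G_i(x_i)\kappa(y_i)e(\lambda_i\cdot y_i)$. This is permitted because $\min(R,T/R)\ge K_2$. It shows that the Siegel transform of this function has $L^p$-norm $\ll\ell\,(\det Q)^{1/4}(1+|\lambda_i|)^\nu$. H\"older's inequality now gives
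\begin{equation}\label{piece}
\M(\psi\omega_Q)\ll\ell^k(\rho_1\cdots\rho_n)^{k/2}.
\end{equation}

Let $j=\lfloor k/2\rfloor+1$. If $\rho_j\ge4/K$, then $\M(\psi\omega_Q)$ is negligible by \eqref{rho} and Lemma \ref{Negl}(ii). So we may assume that the ratios $\theta_r=\rho_{r+1}/\rho_r\le1$ satisfy $\theta_r\asymp1$ for $r>k/2$. The image of $d^*Q$ on the eigenvalues is a constant multiple of
\[
\prod_{i<l}\frac{\rho_i^2-\rho_l^2}{\rho_i\rho_l}\prod_i\frac{d\rho_i}{\rho_i}\ \le\ \prod_{r=1}^{n-1}\theta_r^{-r(n-r)}\prod_i\frac{d\rho_i}{\rho_i}.
\]
Also $\rho_1\cdots\rho_n\asymp\prod_r\theta_r^{n-r}$. By \eqref{piece}, it remains to integrate
\[
\ell^k\prod_{r=1}^{n-1}\theta_r^{(n-r)(k/2-r)}
\]
with respect to $\prod_i d\rho_i/\rho_i$, over a region of volume $O(\log^nK)$. The exponent of $\theta_r$ is non-negative for $r\le k/2$, and it is at least $1$ for $r\le m-1$. Hence the product is $\ll\theta_1\cdots\theta_{m-1}\ll\rho_m<K^{-1/2}$, and the lemma follows.
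\end{proof}

If $k$ is odd, then $m>k/2$ and $\M(\psi\omega^+)$ is negligible by Lemma \ref{Negl}(ii). Let therefore $k=2m$, and put $A_\pm=\sum_{\pm t_i>0}|t_i|u_i\tp u_i$. On the support of $\omega^+$, the $m$th largest eigenvalue of $A_++A_-$ is $\gg T/K$. At a point where also $\|A_+-A_-\|<TK^{-2}$, the same is true of $A_+$ and of $A_-$ separately. Thus, by Lemma \ref{Negl}(i), $\M(\psi\omega^+)$ is negligible unless exactly $m$ of the $t_i$ are positive.

Assume then that $t_1,\dots,t_m>0>t_{m+1},\dots,t_{2m}$, and let $U_1,U_2$ be the upper and lower halves of $U$. At the points just considered we have $\det(U_jU_j\tp)\gg K^{-m}$ for $j=1,2$. Put
\[
\vartheta(U_j)=\vartheta_0\big(K^{m+1}\det(U_jU_j\tp)\big),\qquad\omega_0=\psi\,\omega^+\,\vartheta(U_1)\,\vartheta(U_2),
\]
where $\vartheta_0$ increases smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. By Lemma \ref{Negl}(i) again, $\M(\psi\omega^+)-\M(\omega_0)$ is negligible.

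By Lemma \ref{Negl}(ii), only the subspaces of dimension $m$ matter in $\M(\omega_0)$. Such a subspace contributes nothing unless it projects onto both halves of $\R^{2m}$, that is, unless it is the graph of some $\gamma\in GL_m(\Q)$. For such a matrix put
\[
N=[\Z^m:\Z^m\cap\gamma^{-1}\Z^m],\qquad N'=[\gamma^{-1}\Z^m:\Z^m\cap\gamma^{-1}\Z^m]=N|\det\gamma|.
\]
Both $N\gamma$ and $N'\gamma^{-1}$ are integral. The integer points of the graph project onto $\Z^m\cap\gamma^{-1}\Z^m$, and so we have shown that
\begin{equation}\label{graphs}
\M(\psi)=\sum_{\gamma\in GL_m(\Q)}\frac{I(\gamma,\omega_0)}{N^n}+O(K^{-1/3}),\qquad I(\gamma,\omega)=\int_{\R^{m\times n}}\Phi_\omega(\bx,\gamma\bx)\,d\bx.
\end{equation}
Since $\|F_t\|_2^2\ll\ell$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
N^{-n}I(\gamma,\omega)\ll(NN')^{-n/2}\,\ell^m\,\|\omega\|_\infty.
\end{equation}
This is not enough, as even the number of $\gamma\in GL_m(\Z)$ that occur can be a power of $T$. We call $\gamma$ \emph{monomial} if it has exactly one non-zero entry in each row.

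\begin{lem}\label{Small}
Let $\omega$ be smooth, with support inside that of $\vartheta(U_1)\vartheta(U_2)$. Then
\[
\sum_{\substack{\gamma\ \text{\rm not monomial}\\N,N'\le K_1}}|I(\gamma,\omega)|\ll K_1^{-1}\|\omega\|_{C^\nu}.
\]
\end{lem}

\begin{proof}
Assume that $\|\omega\|_{C^\nu}=1$. We split the $2m$ functions $F_{t_i}$ dyadically, and fix one of the $O(\ell^{2m})$ choices of scales $R_1,\dots,R_m,R_1',\dots,R_m'$. Put $D={\rm diag}(R_j)$, $D'={\rm diag}(R_i')$ and $g=D'^{-1}\gamma D$, so that $g_{ij}=\gamma_{ij}R_j/R_i'$. After the substitution $\bx=DY$, the corresponding piece of $I(\gamma,\omega)$ has absolute value
\[
\Big(\frac{\det D}{\det D'}\Big)^{n/2}\Big|\int b(Y)e^{if(Y)}\,dY\Big|,\qquad f(Y)=-\sum_{i=1}^mt_i\log|y_i|+\sum_{i=1}^m|t_{m+i}|\log|(gY)_i|.
\]
On the support of the amplitude $b$, the rows of $Y$ and $gY$ have lengths in $[\frac12,2]$, and $\sigma_m(Y),\sigma_m(gY)\ge K^{-O(1)}$. We may therefore assume that $\|g\|,\|g^{-1}\|\le K^{O(1)}$. Then $\|b\|_{C^\nu}\le K^{O(1)}$ and $\det D/\det D'=|\det g/\det\gamma|\le K_1^2$.

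The non-zero entries of $\gamma$ and $\gamma^{-1}$ have size at least $1/K_1$. Hence
\[
\gamma_{ij}\neq0\ \Longrightarrow\ R_j<K_1^2R_i',\qquad\qquad(\gamma^{-1})_{ji}\ne0\ \Longrightarrow\ R_i'<K_1^2R_j.
\]
List the $2m$ scales in increasing order, and say that there is a \emph{gap} wherever two consecutive scales have ratio at least $K_1^2$. As $\gamma$ is invertible, the two implications show that equally many of the $R_j$ and of the $R_i'$ lie below any gap. Ordering rows and columns by scale, each gap thus gives a block form
\[
g=\begin{pmatrix}g_1&0\\B&g_2\end{pmatrix}
\]
with $g_1$ and $g_2$ square. Let $\delta$ be the largest value of $\|B\|$ over all gaps, with $\delta=0$ if there are none.

If no gap separates $R_i'$ from $R_j$, then $|\gamma_{ij}|\le K_1^{O(1)}$. Any other non-zero entry lies in one of the blocks $B$, and so satisfies $1/K_1\le|\gamma_{ij}|\le\delta T/K_2^2$. Consequently either $\delta=0$ or $\delta T\ge K_2$, and for $y\ge1$,
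\begin{equation}\label{count}
\#\{\gamma:\ \delta T\le y\}\le K_1^{O(1)}y^{m^2}.
\end{equation}

Suppose first that $\delta>0$, and take a gap with $\|B\|=\delta$. Split $Y$ into the corresponding blocks of rows $Y_1,Y_2$. We replace $Y_1$ by $Y_1O$, which preserves the measure, and integrate first over $O\in SO(n)$. The phase depends on $O$ only through the lengths of the rows of $BY_1O+g_2Y_2$. So on the support of $b$, each of its derivatives in $O$ is $\ll K^{O(1)}\delta T$.

At a point $Y$ of the support, the derivative along $Y_1\mapsto Y_1e^{rJ}$, with $J$ skew-symmetric, equals
\[
{\rm tr}\big(J\,Y_2\tp CY_1\big),\qquad C=g_2\tp\tau B.
\]
Here $\tau$ is diagonal, with entries $|t_{m+i}|/|(gY)_i|^2\asymp T$. In particular $\|C\|\ge K^{-O(1)}\delta T$. Twice the skew-symmetric part of $Y_2\tp CY_1$ is
\[
Y\tp\begin{pmatrix}0&-C\tp\\C&0\end{pmatrix}Y,
\]
whose norm is at least $\sigma_m(Y)^2\|C\|$. Thus the gradient of the phase on $SO(n)$ is at least $K^{-O(1)}\delta T$. Integrating by parts $m^2+1$ times, we bound the integral by $K^{O(1)}(\delta T)^{-m^2-1}$. We sum over dyadic ranges of $\delta T\ge K_2$ using \eqref{count}, and obtain a total of $K_1^{O(1)}/K_2$.

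Suppose next that $\delta=0$. There are $K_1^{O(1)}$ such matrices, and the non-zero entries of $g$ have size at least $K_1^{-O(1)}$. As $\gamma$ is not monomial, some row has non-zero entries in two columns $j\ne l$. Write $Y=P^{1/2}O$, where $P=YY\tp$ and $O$ now has orthonormal rows. Then $dY$ is a constant multiple of $(\det P)^{(n-m-1)/2}\,dP\,dO$, and $f$ depends only on $P$. We have
\[
\frac{\partial^2f}{\partial P_{jl}^2}=-2\sum_{i=1}^m|t_{m+i}|\,\frac{(g_{ij}g_{il})^2}{(gPg\tp)_{ii}^2}.
\]
All the terms have the same sign. So this derivative has size at least $TK_1^{-O(1)}$ on the interval of $P_{jl}$ where every $(gPg\tp)_{ii}$ lies in $[\frac14,4]$. The amplitude and its derivative in $P_{jl}$ are at most $K^{O(1)}$. Van der Corput's second derivative test now gives a total of $K_1^{O(1)}T^{-1/2}$. Summing over the choices of scales proves the lemma.
\end{proof}

For large denominators we group the matrices into Hecke operators.

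\begin{lem}\label{Large}
The terms of \eqref{graphs} with $\max(N,N')>K_1$ have sum $O(K_1^{-1/4})$.
\end{lem}

\begin{proof}
Extend $\psi\omega^+$ to a tame function on $\R^{kn}$ with support in a fixed ball, and apply Fourier inversion. At the cost of a factor $K^{O(1)}$, this reduces us to the weights
\[
\omega=\omega_1(U_1)\,\omega_2(U_2),\qquad\omega_j(U_j)=\vartheta(U_j)\,e(\lambda_j\cdot U_j),
\]
provided that our bound is polynomial in $\lambda=(\lambda_1,\lambda_2)$. For these, $\Phi_\omega=\Phi_1\otimes\Phi_2$, where $\Phi_1$ and $\Phi_2$ have compact support in the space $\mathcal R$ of $m\times n$ matrices of rank $m$.

Let $\Gamma=GL_m(\Z)$ and $\Psi_j(\bx)=\sum_{\gamma\in\Gamma}\Phi_j(\gamma\bx)$. By unfolding,
\[
\|\Psi_j\|^2_{L^2(\Gamma\backslash\mathcal R)}=\sum_{\gamma\in\Gamma}\int\Phi_j(\bx)\overline{\Phi_j(\gamma\bx)}\,d\bx.
\]
Up to complex conjugation, the summands are integrals $I(\gamma,\cdot)$ for suitable parameters $t_i$, with $N=N'=1$. Only $2^mm!$ elements of $\Gamma$ are monomial. So \eqref{CS} and Lemma \ref{Small} give $\|\Psi_j\|^2\ll\ell^m(1+|\lambda|)^\nu$.

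Let $\mathcal G$ be the set of $\gamma$ with given $N$ and $N'$. It is invariant under $\Gamma$ on both sides, and
\[
\sum_{\gamma\in\mathcal G}I(\gamma,\omega)=\int_{\Gamma\backslash\mathcal R}\Psi_1(\bx)\sum_{\gamma\in\Gamma\backslash\mathcal G}\Psi_2(\gamma\bx)\,d\bx.
\]
By the Cauchy--Schwarz inequality, this has absolute value at most
\[
|\Gamma\backslash\mathcal G|^{1/2}\,|\mathcal G/\Gamma|^{1/2}\,(N/N')^{n/2}\,\|\Psi_1\|\,\|\Psi_2\|.
\]
The cosets $\Gamma\gamma$ and $\gamma\Gamma$ are determined by the lattices $\gamma^{-1}\Z^m$ and $\gamma\Z^m$ respectively. A lattice of rank $m$ has $O(N^{m-1+\epsilon})$ sublattices of index $N$, and equally many superlattices. So both coset spaces have $O((NN')^{m-1+\epsilon})$ elements, and
\[
N^{-n}\sum_{\gamma\in\mathcal G}I(\gamma,\omega)\ll(NN')^{m-1-n/2+\epsilon}\,\ell^m(1+|\lambda|)^\nu.
\]
Since $n\ge2m+1$, the exponent is at most $-\frac32+\epsilon$. The sum over $\max(N,N')>K_1$ therefore saves a factor $K_1^{-1/2+\epsilon}$, which is enough.
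\end{proof}

We are left with the monomial matrices with $N,N'\le K_1$. If the non-zero entries of such a matrix are $\pm a_i/b_i$ in lowest terms, then $N=\prod b_i$ and $N'=\prod a_i$. The rows of $U_2$ are now those of $U_1$, up to order and sign, and $\omega_0=\psi$ unless $\det(U_1U_1\tp)\ll K^{-1}$. This exceptional set of directions has measure $O(K^{-c})$ for some $c>0$.

In polar coordinates we see that replacing $\omega_0$ by $\psi$ changes each term of \eqref{graphs} by $O(K^{-c}(NN')^{-n/2}\ell^m)$. These errors are summable, as $n\ge3$. By \eqref{CS}, we may then drop the condition $N,N'\le K_1$ at a cost of $O(K_1^{-1/4})$. The complete sum over monomial matrices factorizes, and we arrive at the following formula.

\begin{prop}\label{Wick}
With the notation of \eqref{goal}, we have for every $A>0$
\[
\int_{X_n}\prod_{i=1}^k\Theta G_i\,d\mu=\sum_{\mathcal P}\prod_{(i,j)\in\mathcal P}\mathcal C_{ij}+O_A(\ell^{-A}),
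\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,k\}$ into pairs $(i,j)$ with $t_i>0>t_j$, and
\[
\mathcal C_{ij}=2\Big(\int_{S^{n-1}}\psi_i\psi_j\Big)\sum_{\substack{a,b\ge1\\(a,b)=1}}\frac{(a/b)^{-it_j}}{(ab)^{n/2}}\int_0^\infty W(r)\,W\Big(\frac{ar}b\Big)\,r^{-i(t_i+t_j)}\,\frac{dr}r.
\]
\end{prop}

We always have $\mathcal C_{ij}\ll\ell$. Since $W$ has bounded variation, integration by parts gives
\begin{equation}\label{far}
\mathcal C_{ij}\ll1\qquad\text{if }|t_i+t_j|\ge1.
\end{equation}
If $t_i=-t_j=t$, the integral over $r$ is $\ell+O(\log K_2+|\log(a/b)|)$. The sum over $a$ and $b$ produces $|\zeta(\frac n2+it)|^2/\zeta(n)$, and ${\rm vol}(S^{n-1})=2\zeta(n)/\xi(n)$. Writing $\langle\,\cdot\,\rangle$ for the average over the sphere, we get
\begin{equation}\label{var}
\mathcal C_{ij}=\frac{4|\zeta(\frac n2+it)|^2}{\xi(n)}\,\langle\psi_i\psi_j\rangle\,\ell+O\big((\log\ell)^4\big)\qquad\text{if }t_i=-t_j=t.
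\end{equation}

Now let $T\le t\le2T$, and put $\mathcal E_t=\Theta F_t/(2\zeta(\frac n2+it))$. We have $\overline{F_t}=F_{-t}$. Taking all $\psi_i=1$, with $a$ of the $t_i$ equal to $t$ and $b$ of them equal to $-t$, we find that
\[
\int_{X_n}\mathcal E_t^{\,a}\,\overline{\mathcal E_t}^{\,b}\,d\mu=\delta_{a,b}\,a!\Big(\frac{\ell}{\xi(n)}\Big)^a+O\big(\ell^{\frac{a+b}2-1}(\log\ell)^4\big).
\]
In particular $\|\mathcal E_t\|_p\ll\ell^{1/2}$. Theorem \ref{Global} now follows from \eqref{trim} and H\"older's inequality.

\section{Proof of Theorem \ref{Local}}

Here $2(a+b)\le p$. For large $t$, let $T$ be the power of $2$ with $T\le t<2T$, and put
\[
\tilde{\mathcal E}_t=(\xi(n)/\ell)^{1/2}\,\mathcal E_t,\qquad f_t=\tilde{\mathcal E}_t^{\,a}\,\overline{\tilde{\mathcal E}_t}^{\,b}-\delta_{a,b}\,a!.
\]
The functions $f_t$ are bounded in $L^2(X_n)$. In view of \eqref{trim} and the boundedness of $E-E\reg$ on $\Omega$, it suffices to show that they tend weakly to zero.

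Fix a non-zero traceless symmetric matrix $S$, and let $g=e^{S/t}$. For a fixed integer $j$ and $u=x/|x|$, we have
\[
F_t(xg^j)=\psi_j(u)\,|x|^{-n/2-it}\,W(|xg^j|),\qquad\psi_j(u)=|ug^j|^{-n/2-it}.
\]
The function $\psi_j$ is even, its derivatives are bounded independently of $t$, and it tends uniformly to $\exp(-ij\,uSu\tp)$. The difference $W(|xg^j|)-W(|x|)$ is supported in $O(1)$ dyadic ranges. So Lemma \ref{OneScale} shows that $\Theta F_t(Lg^j)-\Theta(\psi_jF_t)(L)$ is bounded in $L^p$.

By Proposition \ref{Wick} and \eqref{var}, the joint moments of order at most $p$ of $\tilde{\mathcal E}_t(Lg^j)$ and $\tilde{\mathcal E}_t(L)$ therefore converge. Their limits are the moments of a circularly symmetric pair of standard complex Gaussians with correlation
\[
\varrho_j=\big\langle\exp(-ij\,uSu\tp)\big\rangle.
\]
The covariance of two fixed polynomials, one in each of these Gaussians and its conjugate, is $O(|\varrho_j|)$. Hence
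\[
\limsup_{t\to\infty}\Big|\int_{X_n}f_t(Lg^j)\overline{f_t(L)}\,d\mu(L)\Big|\ll|\varrho_j|,
\]
with an implied constant independent of $j$. The function $uSu\tp$ has an absolutely continuous distribution on the sphere, so $\varrho_j\to0$ as $|j|\to\infty$.

Now let $w\in L^2(X_n)$ and fix $J\ge1$. For each $j\le J$ the matrix $g^j$ tends to the identity, so $\|w(\cdot\,g^{-j})-w\|_2\to0$. When integrating against $w$, we may thus replace $f_t$ by $J^{-1}\sum_{j=1}^Jf_t(\cdot\,g^j)$. By the Cauchy--Schwarz inequality,
\[
\limsup_{t\to\infty}\Big|\int_{X_n}f_t\,w\,d\mu\Big|^2\ll\frac{\|w\|_2^2}{J}\sum_{|j|<J}|\varrho_j|.
\]
Letting $J\to\infty$ completes the proof.

\section{Proof of Theorem \ref{Epstein}}

Here $4k\le p$. Fix a rational number $1<\beta\le2$, and for $T$ a power of $2$ put
\[
M_T(L)=\frac1{T\ell^k}\int_T^{\beta T}|\Theta F_t(L)|^{2k}\,dt.
\]
The Dirichlet series of $\zeta(s)^k$ converges absolutely on ${\rm Re}(s)=\frac n2$, and its mean square on this line is $\sum_jd_k(j)^2j^{-n}$. So Proposition \ref{Wick} and \eqref{var} show that $\int M_T\,d\mu\to(\beta-1)c_k$, where $c_k$ is the coefficient of $T\log^kT$ in the theorem.

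To bound the variance, apply Proposition \ref{Wick} to $|\Theta F_t|^{2k}|\Theta F_{t'}|^{2k}$. The pairings which do not join a $t$-factor to a $t'$-factor give the product of the means, up to $O(\ell^{-A})$. Any other pairing makes at least two such joins. By \eqref{far}, the covariance is therefore $O(\ell^{2k-2})$ if $|t-t'|\ge1$, and it is $O(\ell^{2k})$ in all cases. Hence $M_T$ has variance $O(\ell^{-2})$. This is summable over the powers of $2$, so $M_T(L)\to(\beta-1)c_k$ for almost every $L$.

Next, \eqref{trim} gives
\[
\sum_T\int_{X_n}\frac1{T\ell^{2k}}\int_T^{2T}\big|Z\reg(L,\tfrac n2+it)-\Theta F_t(L)\big|^{4k}\,dt\,d\mu(L)\ll\sum_T\frac{(\log\ell)^{16k}}{\ell^{2k}}<\infty.
\]
So the normalized inner integral tends to zero for almost every $L$. Also $Z-Z\reg=O_L(1)$. By the inequalities of H\"older and Minkowski, for almost every $L$ we get
\[
\int_T^{\beta T}|Z(L,\tfrac n2+it)|^{2k}\,dt\sim(\beta-1)\,c_k\,T\log^kT
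\]
along the powers of $2$, simultaneously for all rational $\beta\in(1,2]$. Summing over dyadic intervals, and using that the integrand is non-negative, we obtain the asymptotic formula.

For \eqref{pointwise}, let $D(t)=\sum_{1\le R\le T/64}\Theta F_{t,R}$. By Lemma \ref{Approx}, we have $Z(L,\frac n2+it)=D(t)(L)+O_L(1)$ for $T\le t\le 2T$. Lemma \ref{OneScale} gives $\|D(t)\|_p\ll\ell$ and $\|D'(t)\|_p\ll\ell^2$. From
\[
\max_{T\le t\le2T}|D(t)|^p\le\frac1T\int_T^{2T}|D(t)|^p\,dt+p\int_T^{2T}|D(t)|^{p-1}|D'(t)|\,dt,
\]
we see that the maximum has mean $O(T\ell^{p+1})$ over $X_n$. By the Borel--Cantelli lemma, for almost every $L$ it is at most $T\ell^{p+3}$ for all large powers $T$ of $2$. This implies \eqref{pointwise}.

\section{Proof of Theorem \ref{Fail}}

We first produce large values at a single point; compare \cite{Bl}. The interior of $\Omega$ contains a lattice $L_0$ which is a scalar multiple of a sublattice of $\Z^n$. For some $\alpha>0$ we then have $Z(L_0,s)=\sum_{j\ge1}r(j)(\alpha j)^{-s/2}$, where $r(j)$ counts the vectors with $|v|^2=\alpha j$.

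Fix a small $\epsilon>0$, and for large $T$ put
\[
H=T^{1-\epsilon},\qquad M=T^{1-2\epsilon},\qquad w(t)=H^{-1}e^{-\pi(t-T)^2/H^2}.
\]
For positive integers $j$ and $j'$ we have
\begin{equation}\label{gauss}
\Big|\int_{\R}(j/j')^{it/2}\,w(t)\,dt\Big|=\exp\Big(-\frac{H^2\log^2(j/j')}{16\pi}\Big).
\end{equation}
If $M<j\le2M$ and $j'\ne j$, then $H|\log(j/j')|\gg T^\epsilon$. In the next integral we move the contour to ${\rm Re}(s)=n+1$, passing a pole with negligible residue, and integrate term by term. By \eqref{gauss}, we get
\[
\int_{\R}Z(L_0,\tfrac n2+it)\,(\alpha j)^{it/2}\,w(t)\,dt=r(j)(\alpha j)^{-n/4}+O_A(T^{-A}),\qquad M<j\le2M.
\]
Again by \eqref{gauss}, the functions $(\alpha j)^{-it/2}$ in this range are orthonormal with respect to $w(t)\,dt$, up to negligible errors. Since $\sum_{M<j\le2M}r(j)\gg M^{n/2}$, the inequalities of Bessel and Cauchy--Schwarz give
\[
\int_{\R}|Z(L_0,\tfrac n2+it)|^2\,w(t)\,dt\gg\sum_{M<j\le2M}\frac{r(j)^2}{j^{n/2}}\gg M^{n/2-1}.
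\]
The part of the integral outside $[T/2,2T]$ is negligible. Hence there is $t\in[T/2,2T]$ with $|E(L_0,\frac n2+it)|\gg T^{(n-2)/4-n\epsilon}$.

The function $E(\cdot,\frac n2+it)$ lifts to a Laplace eigenfunction, with eigenvalue $O(T^2)$, on the symmetric space $SL_n(\R)/SO(n)$. This space has dimension $d=(n-1)(n+2)/2$. The interior estimate for elliptic equations, applied on a ball of radius $1/T$ about $L_0$, gives
\[
\int_\Omega|E(L,\tfrac n2+it)|^q\,d\mu(L)\gg T^{-d}\,|E(L_0,\tfrac n2+it)|^q\gg T^{q(n-2)/4-d-qn\epsilon}.
\]
The exponent is positive for small $\epsilon$, because $q>4d/(n-2)=2n+6+8/(n-2)$. This proves the theorem.

\begin{thebibliography}{CDK}

\bibitem[AS]{AS} J. Andersson and A. S\"odergren, \emph{On the universality of the Epstein zeta function}, Comment. Math. Helv. \textbf{95} (2020), 183--209.

\bibitem[Be]{Be} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A \textbf{10} (1977), 2083--2091.

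\bibitem[Bl]{Bl} V. Blomer, \emph{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu \textbf{19} (2020), 581--596.

\bibitem[BG]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem[CDK]{CDK} D. Chatzakos, C. Darreye and I. Kaneko, \emph{Mean values and quantum variance for degenerate Eisenstein series of higher rank}, arXiv:2311.14184.

\bibitem[DK1]{DK1} G. Djankovi\'c and R. Khan, \emph{A conjecture for the regularized fourth moment of Eisenstein series}, J. Number Theory \textbf{182} (2018), 236--257.

\bibitem[DK2]{DK2} G. Djankovi\'c and R. Khan, \emph{On the random wave conjecture for Eisenstein series}, Int. Math. Res. Not. IMRN (2020), no. 23, 9694--9716.

\bibitem[HS]{HS} W. Heap and A. Sahay, \emph{The fourth moment of the Hurwitz zeta function}, J. Reine Angew. Math. \textbf{818} (2025).

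\bibitem[HR]{HR} D. A. Hejhal and B. N. Rackner, \emph{On the topography of Maass waveforms for $PSL(2,\Z)$}, Experiment. Math. \textbf{1} (1992), 275--305.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem[Hu]{Hu} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. \textbf{371} (2018), 1497--1543.

\bibitem[LS]{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $PSL_2(\Z)\backslash\mathbb H^2$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{81} (1995), 207--237.

\bibitem[Ro]{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955), 249--287.

\bibitem[Sc]{Sc} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.

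\bibitem[SS1]{SS1} A. Str\"ombergsson and A. S\"odergren, \emph{On the generalized circle problem for a random lattice in large dimension}, Adv. Math. \textbf{345} (2019), 1042--1074.

\bibitem[SS2]{SS2} A. Str\"ombergsson and A. S\"odergren, \emph{On a mean value formula for multiple sums over a lattice and its dual}, arXiv:2211.05454.

\bibitem[Te]{Te} A. Terras, \emph{Bessel series expansions of the Epstein zeta function and the functional equation}, Trans. Amer. Math. Soc. \textbf{183} (1973), 477--486.

\bibitem[Za]{Za} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 415--437.

\bibitem[Zh]{Zh} L. Zhang, \emph{Quantum unique ergodicity of degenerate Eisenstein series on $GL(n)$}, Comm. Math. Phys. \textbf{369} (2019), 1--48.

\bibitem[Zhu]{Zhu} T. Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.

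\end{thebibliography}

\end{document}
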